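# The optimal angle of the $H^\infty$ calculus for noncommutative diffusion semigroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the generator of every noncommutative diffusion semigroup on a semifinite von Neumann algebra has a bounded $H^\infty$ calculus on $L^p$, $1<p<\infty$, of every angle greater than $\arcsin|1-2/p|$. This angle is optimal. No positivity, complete boundedness or dilation is assumed. This answers a question of Junge, Le Merdy and Xu in full, and lowers the best known angle even for symmetric quantum Markov semigroups. We also prove that every semigroup which is contractive on $L^1$ and $L^\infty$, selfadjoint or not, has a bounded $H^\infty$ calculus of every angle greater than $\pi/2$.

## 1. Introduction

Let $\mathcal M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$. Write $L^p=L^p(\mathcal M,\tau)$ and $\langle x,y\rangle=\tau(y^*x)$. We use the standard duality and interpolation properties of these spaces [PX]. Put
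$$\Sigma_\theta=\{z\neq0:|\arg z|<\theta\},\qquad \omega_p=\arcsin|1-2/p|,\qquad q=p/(p-1),$$
with the convention $\overline\Sigma_0=[0,\infty)$.

An *absolute contraction* is a contraction $T$ on $L^2$ such that $\|Tx\|_s\le\|x\|_s$ for $x\in L^2\cap L^s$ and $s=1,\infty$. Then $T^*$ is also an absolute contraction, and $T$ acts contractively on every $L^p$, $1<p<\infty$.

A $C_0$-semigroup $T_t=e^{-tL}$ of absolute contractions on $L^2$ is a $C_0$-semigroup on each such $L^p$, with generator $-L_p$. The *noncommutative diffusion semigroups* of [JLX, Chapter 5] are the weak\* continuous semigroups of normal, $\tau$-selfadjoint contractions on $\mathcal M$. They induce $C_0$-semigroups of selfadjoint absolute contractions.

We say that $L_p$ has a *bounded $H^\infty(\Sigma_\theta)$ calculus* if it is sectorial of angle less than $\theta$ and
$$\|m(L_p)\|\le C\sup_{\Sigma_\theta}|m|\qquad\text{for all } m\in H_0^\infty(\Sigma_\theta).$$
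Here $H^\infty_0$ consists of the bounded holomorphic functions with power decay at $0$ and $\infty$.

### Previous results

For commutative $\mathcal M$ and selfadjoint $T_t$, Cowling [Co] obtained the calculus for $\theta>\pi|1/2-1/p|$. Carbonaro and Dragičević [CD] lowered this to $\theta>\omega_p$ using a Bellman function. The Ornstein–Uhlenbeck semigroup shows that $\omega_p$ cannot be lowered [GMMST, Theorem 2]. He [He] recently found the optimal angle on the lattices $L^p(\ell^s)$. Without selfadjointness, dilation and transference give every angle $\theta>\pi/2$ in the commutative case; see [HP].

For general $\mathcal M$, Junge, Le Merdy and Xu [JLX, Remark 5.9] asked whether Cowling's theorem holds for all noncommutative diffusion semigroups. They proved it for several families. The best general results I know of are the following.

* Jiao and Wang [JW] obtained $\theta>\pi|1/2-1/p|$ for *unital completely positive* selfadjoint semigroups on *finite* algebras. They use a dilation theorem of Junge, Ricard and Shlyakhtenko.
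* Arhancet [Ar] obtained the same angle for selfadjoint semigroups of *factorizable* Markov maps, again by dilation.
* Kriegler [Kr] obtained the optimal angle of *analyticity* under additional hypotheses. Analyticity does not by itself give a bounded calculus.

### New results

**Theorem A.** *Let $(T_t)$ be a $C_0$-semigroup of selfadjoint absolute contractions, for instance any noncommutative diffusion semigroup. Let $1<p<\infty$ and $\omega_p<\theta<\pi$. Then $L_p$ has a bounded $H^\infty(\Sigma_\theta)$ calculus. With $m(L)$ defined by the spectral theorem and $m(0)=0$,*
$$\|m(L)\|_{L^p\to L^p}\le C_{p,\theta}\sup_{\Sigma_\theta}|m|\qquad(m\in H^\infty(\Sigma_\theta)),$$
$$\|L^{is}\|_{L^p\to L^p}\le C_p(1+|s|)^{5/2}e^{\omega_p|s|}\qquad(s\in\mathbb R).$$

For $p\ne2$ we have $\omega_p<\pi|1/2-1/p|$. On $L^4$, for example, the angle drops from $\pi/4$ to $\pi/6$. The angle $\omega_p$ is optimal by the commutative example above. The exponent $5/2$ is not claimed to be optimal: in the commutative case [CD] gives $1/2$.

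The constants do not depend on $\mathcal M$. If the $T_t$ are complete contractions, the theorem therefore applies uniformly to $\mathcal M\otimes M_N$, and the calculus is completely bounded.

**Theorem B.** *Let $(T_t)$ be any $C_0$-semigroup of absolute contractions, and let $1<p<\infty$.*

1. *$L_p$ has a bounded $H^\infty(\Sigma_\theta)$ calculus for every $\theta\in(\pi/2,\pi)$.*
2. *If $(T_t)$ is bounded analytic on $L^2$, then $L_p$ has a bounded $H^\infty(\Sigma_\theta)$ calculus for some $\theta<\pi/2$, and it has maximal regularity.*

Translations on $\mathbb R$ show that $\pi/2$ is optimal in part 1. Part 2 is the noncommutative form of Lamberton's theorem [La]. Theorem B covers the non-factorizable Markov semigroups of Haagerup and Musat [HM], which have no Markov dilation.

Both theorems follow from a bilinear embedding.

**Theorem C.** *Let $(T_t)$ be a $C_0$-semigroup of absolute contractions. Let $1<p<\infty$, $p\neq2$, and $0<\phi\le\pi/2-\omega_p$. Suppose that $(T_t)$ extends to an analytic semigroup of contractions $(T_z)_{z\in\Sigma_\phi}$ on both $L^2$ and $L^p$. Then, for $0<\varepsilon\le\phi$ and $|\psi|\le\phi-\varepsilon$,*
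$$\int_0^\infty|\langle L_pT_{te^{i\psi}}f,g\rangle|\,dt\le C_{p,\phi}\,\varepsilon^{-3}\|f\|_p\|g\|_q. \tag{1}$$
*Moreover, $L_p$ has a bounded $H^\infty(\Sigma_\theta)$ calculus for every $\theta\in(\pi/2-\phi,\pi)$, with a constant depending only on $p,\phi,\theta$.*

### Method and credits

The starting point is an idea of Morelato and Poggio [MP, Sections 3–5], developed for divergence-form operators. They cut off two flows $u\in L^p$ and $v\in L^q$ at the coupled heights $|u|^p\sim|v|^q\sim n$. They do not repair the resulting loss of convexity of the Bellman function. Instead they dominate the errors by the dissipations of $\|u\|_p^p$ and $\|v\|_q^q$ taken separately.

In [MP] this justifies a limit $n\to\infty$. We use it at all heights at once and sum the errors. The two-variable Bellman function, whose definition requires comparing $|u|^p$ with $|v|^q$ pointwise, is then no longer needed. At each height we differentiate $\|b+sw\|_r^r$, where $w$ and $b$ are truncations of $u$ and $v$, and $r$ is slightly larger than $p$. This is a function of a single operator, so a sharp commutative inequality applies to it.

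We truncate $u$ by a parabolic obstacle problem. Elliptic obstacle problems have recently replaced Calderón–Zygmund decompositions in [OSS] and [He]. Lemma 1 adapts the finite-matrix reduction of [HKV]. The Yosida argument in Section 6 appears, for commutative algebras, in [EGH]. That paper also varies a diagonal form polynomially, as we do in Lemma 7.

## 2. Functions of one element

Put $X=L^2\cap\mathcal M$ and $S=L^1\cap\mathcal M$. Let $T$ be an absolute contraction, and set
$$A=I-T,\qquad a(x,y)=\langle Ax,y\rangle,\qquad a^*(x,y)=\langle A^*x,y\rangle,\qquad E(x)=\operatorname{Re}a(x,x).$$
Then $E^{1/2}$ is a seminorm on $L^2$, and $E$ does not change when $T$ is replaced by $T^*$.

Let $x=U|x|$ be the polar decomposition. For $h:[0,\infty)\to\mathbb R$ with $h(0)=0$, write
$$h[x]=Uh(|x|)=h(|x^*|)U,\qquad x^{[s]}=U|x|^s,\qquad x\wedge\lambda=U\min(|x|,\lambda).$$
We use the same notation for complex numbers. For odd $n$ we have $x^{[n]}=x(x^*x)^{(n-1)/2}$. Call $x$ *simple* if $|x|$ has finite spectrum and its support has finite trace.

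**Lemma 1.** *For simple $x$ there is a finitely supported positive measure $\Pi$ on $\mathbb C^2$, carried by $\{|\zeta|,|\eta|\le\|x\|_\infty\}$, such that for all real $h,k$ vanishing at $0$,*
$$a(h[x],k[x])=\int(h[\eta]-h[\zeta])\overline{k[\eta]}\,d\Pi(\zeta,\eta),\qquad \int h(|\zeta|)\,d\Pi=\int h(|\eta|)\,d\Pi .$$
*In particular,*
$$E(h[x])=\tfrac12\int|h[\zeta]-h[\eta]|^2\,d\Pi. \tag{2}$$

*Proof.* Write $|x|=\sum_j s_jP_j$ with $s_j>0$ and orthogonal projections $P_j$. Put $U_j=UP_j$, $\tau_j=\tau(P_j)$ and
$$t_{lj}=\langle TU_j,U_l\rangle=\xi_{lj}|t_{lj}|,\qquad|\xi_{lj}|=1.$$
We have $\|U_j\|_1=\tau_j$, and $\|\sum_j c_jU_j\|_\infty\le1$ whenever all $|c_j|\le1$. Contractivity on $L^\infty$ and on $L^1$ therefore gives
$$\sum_j|t_{lj}|\le\tau_l,\qquad\sum_l|t_{lj}|\le\tau_j .$$
Define
$$\Pi=\sum_{l,j}|t_{lj}|\,\delta_{(\xi_{lj}s_j,\,s_l)}+\sum_j\Big(\tau_j-\sum_l|t_{lj}|\Big)\delta_{(s_j,0)}+\sum_l\Big(\tau_l-\sum_j|t_{lj}|\Big)\delta_{(0,s_l)} .$$
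The integrals of $h(|\zeta|)$ and $h(|\eta|)$ both equal $\sum_j\tau_jh(s_j)$. Also
$$\int h[\eta]\overline{k[\eta]}\,d\Pi=\langle h[x],k[x]\rangle,\qquad \int h[\zeta]\overline{k[\eta]}\,d\Pi=\langle Th[x],k[x]\rangle .$$
The assertions follow. ∎

We need two standard scalar facts. First, locally uniformly in $s\in(1,\infty)$,
$$\frac{|\zeta|^s-|\eta|^s}{s}-\operatorname{Re}\big((\zeta-\eta)\overline{\eta^{[s-1]}}\big)\;\approx\;|\zeta-\eta|^2(|\zeta|+|\eta|)^{s-2}\;\approx\;\big|\zeta^{[s/2]}-\eta^{[s/2]}\big|^2. \tag{3}$$
Second, there is the Liskevich–Perelmuter inequality [LP]:
$$(\zeta-\eta)\overline{(\zeta^{[s-1]}-\eta^{[s-1]})}\in\overline\Sigma_{\omega_s}. \tag{4}$$
To see (4), integrate along the segment from $\eta$ to $\zeta$. The integrand is a positive multiple of $(s-1)c^2+d^2+i(s-2)cd$ with $c,d$ real, and $\tan\omega_s=|s-2|/(2\sqrt{s-1})$.

**Lemma 2.** *Let $1<s<\infty$.*

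(a) *If $x\in X$, $h(0)=0$ and $h$ is $\ell$-Lipschitz on $[0,\|x\|_\infty]$, then $E(h[x])\le\ell^2E(x)$.*

(b) *For $x\in L^s$, $\operatorname{Re}a(x,x^{[s-1]})\approx E(x^{[s/2]})$, locally uniformly in $s$.*

(c) *If $n\ge3$ is odd, $x\in X$ and $z=x^{[(n+1)/2]}$, then $|a(x,x^{[n]})|\le C_n|a(z,z)|$.*

(d) *If $T=T^*$ and $x\in L^s$, then $a(x,x^{[s-1]})\in\overline\Sigma_{\omega_s}$.*

(e) *For $x,y\in L^s$, $\langle x-y,x^{[s-1]}-y^{[s-1]}\rangle\in\overline\Sigma_{\omega_s}$.*

*Proof.* In (a)–(d) we may assume that $x$ is simple. Indeed, replace $x$ by $h_N[x]$, where the $h_N$ are step functions vanishing near $0$, with $0\le h_N(t)\le t$ and $h_N(t)\to t$. Then use dominated convergence.

(a) For $|\xi|=1$, both sides of
$$|h(t)-\xi h(t')|^2\le\ell^2|t-\xi t'|^2$$
are affine in $\operatorname{Re}\xi$. The inequality holds for $\xi=\pm1$, hence for all $\xi$. Apply (2).

(b) By Lemma 1, $\operatorname{Re}a(x,x^{[s-1]})$ is the $\Pi$-integral of the left side of (3). Apply (2).

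(c) The real part is covered by (b) with $s=n+1$. Put $l=(n-1)/2\ge1$. By Lemma 1,
$$\operatorname{Im}a(x,x^{[n]})-\operatorname{Im}a(z,z)=\int|\eta|^l\big(|\zeta|^l-|\eta|^l\big)\operatorname{Im}(\zeta\bar\eta)\,d\Pi .$$
Since $|\operatorname{Im}(\zeta\bar\eta)|\le|\eta||\zeta-\eta|$, the integrand has modulus at most $C_n|\zeta-\eta|^2(|\zeta|+|\eta|)^{n-1}$. By (2) and (3), the integral has modulus at most $C_nE(z)$.

(d) Selfadjointness gives $\int h[\zeta]\overline{k[\eta]}\,d\Pi=\int h[\eta]\overline{k[\zeta]}\,d\Pi$. Hence $a(x,x^{[s-1]})$ is one half of the $\Pi$-integral of the expression in (4).

(e) Apply (d) to the flip $(x,y)\mapsto(y,x)$ on $\mathcal M\oplus\mathcal M$. ∎

Applied to the flip, (a) gives $\|h[x]-h[y]\|_2\le\ell\|x-y\|_2$. In particular, the energies integrated below depend continuously on their parameters.

## 3. A chain rule estimate

Throughout Sections 3–5 we assume:

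> **(H)** $2<p<\infty$, $0<\phi<\pi/2$, and $e^{-zA}$ is a contraction on $L^2$ and on $L^p$ for $|\arg z|\le\phi$.

Implicit constants in these sections depend only on $p$ and $\phi$. By the Lumer–Phillips theorem, the contractivity in (H) is equivalent to
$$a(x,x^{[s-1]})\in\overline\Sigma_{\pi/2-\phi}\qquad(x\in L^s,\ s\in\{2,p\}).$$
The case $s=2$ gives the Cauchy–Schwarz inequality for sectorial forms:
$$|a(x,y)|\le(1+\cot\phi)\,E(x)^{1/2}E(y)^{1/2}. \tag{5}$$
The same inequality holds for $a^*$.

Fix $\alpha=(1+q)/4$, so that $1<2\alpha<q<2$. Define
$$\kappa(t)=\min(t,t^\alpha),\qquad W(x)=E(\kappa[x]).$$
The quantity $W$ will dominate all errors caused by truncating the $L^q$ flow.

**Lemma 3.** (a) *Let $h$ be Lipschitz, with $h(0)=0$ and $|h'(t)|\le\ell\min(1,t^{\alpha-1})$ a.e. Then $E(h[x])\le4\ell^2W(x)$ for $x\in X$.*

(b) *For $x\in S$,*
$$\int_0^\infty W(x/\rho)\,\rho^{q-1}d\rho\lesssim E(x^{[q/2]}).$$

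*Proof.* (a) The function $h\circ\kappa^{-1}$ is $2\ell$-Lipschitz. Apply Lemma 2(a) to $\kappa[x]$.

(b) With $R=|\zeta|+|\eta|$ we have
$$|\kappa[\zeta]-\kappa[\eta]|\lesssim|\zeta-\eta|\min(1,R^{\alpha-1}).$$
Indeed, suppose $|\eta|\le|\zeta|$. If $|\zeta-\eta|\ge|\zeta|/2$, bound the left side by $2\kappa(|\zeta|)$. Otherwise integrate along the segment, using that the local Lipschitz constant at $\xi$ is at most $\kappa(|\xi|)/|\xi|$.

Since $2\alpha<q<2$, it follows that
$$\int_0^\infty|\kappa[\zeta/\rho]-\kappa[\eta/\rho]|^2\rho^{q-1}d\rho\lesssim|\zeta-\eta|^2\int_0^\infty\min\big(1,(\rho/R)^{2-2\alpha}\big)\rho^{q-3}d\rho\approx|\zeta-\eta|^2R^{q-2}.$$
For simple $x$, integrate against $\Pi$ and use (2) and (3). The general case follows by approximation and Fatou's lemma. ∎

The form $E$ need not come from a derivation. It nevertheless satisfies a Leibniz inequality for the Jordan triple product $\{x,y,z\}=\frac12(xy^*z+zy^*x)$.

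**Lemma 4.** *For $R>0$, define a norm on $X$ by $N(z)=\|z\|_\infty+E(z)^{1/2}/R$. Then*
$$N(\{x,y,z\})\le14\,N(x)N(y)N(z).$$

*Proof.* Lemma 2(a) gives $E(z^{[3]})^{1/2}\le3\|z\|_\infty^2E(z)^{1/2}$. Hence $N(z^{[3]})\le N(z)^3$. Normalize $N(x)=N(y)=N(z)=1$. With normalized Haar measure on $\mathbb T^3$,
$$\{x,y,z\}=\frac12\int_{\mathbb T^3}\bar\xi_1\xi_2\bar\xi_3\,(\xi_1x+\xi_2y+\xi_3z)^{[3]}\,d\xi .$$
The right side has norm at most $27/2$. ∎

Let $\beta(t)=t/(1+t^2)$, so that $\beta[x]=x(1+x^*x)^{-1}$ and $\|\beta[x]\|_\infty\le1/2$. Differentiating the inverse shows that the derivative of $x\mapsto\beta[x]$ is the real-linear map
$$\Lambda_xk=(1+xx^*)^{-1}k(1+x^*x)^{-1}-\beta[x]\,k^*\beta[x].$$
By cyclicity of the trace, $\Lambda_x$ is symmetric for $\operatorname{Re}\langle\cdot,\cdot\rangle$.

**Lemma 5.** *If $x,k\in X$ and $\|k\|_\infty\le1$, then*
$$|a(x,\Lambda_xk)|+|a^*(x,\Lambda_xk)|\lesssim W(x)+W(x)^{1/2}E(k)^{1/2}.$$

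*Proof.* We use only absolute contractivity and (5), so it suffices to treat $a$. Write $W=W(x)$. Take any $R>(W+E(k))^{1/2}$ and let $N$ be the norm of Lemma 4. Then $N(k)\le2$. For $c,b\in X$ put
$$\Phi(c,b)=(1-cc^*)k(1-c^*c)-bk^*b=k-2\{c,c,k\}+\{c,\{c,k,c\},c\}-\{b,k,b\}.$$
By Lemma 4, $\Phi$ is bounded and Lipschitz for $N$ on $N$-bounded sets, with constants independent of $R$ and $k$. With $\sigma(t)=t(1+t^2)^{-1/2}$ we have
$$\Lambda_xk=\Phi(\sigma[x],\beta[x]).$$

*Step 1: localizing $\Lambda_xk$.* Let $\chi_j$ equal $0$ on $[0,2^{j-1}]$, equal $1$ on $[2^j,\infty)$, and be affine in between. For $j\ge0$ define
$$\sigma_j=\sigma+\chi_{j-1}(1-\sigma),\qquad\beta_j=(1-\chi_{j-1})\beta,\qquad k_j=\Phi(\sigma_j[x],\beta_j[x]).$$
The functions $\sigma_j-\sigma$ and $\beta_j-\beta$ vanish on $[0,2^{j-2}]$. They are $O(2^{-j})$, and their derivatives are $O(t^{-2})$. Lemma 3(a) therefore gives
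$$N(\sigma[x])+N(\beta[x])\lesssim1,\qquad N(\sigma_j[x]-\sigma[x])+N(\beta_j[x]-\beta[x])\lesssim2^{-j}.$$
Consequently
$$E(\Lambda_xk)^{1/2}\lesssim R,\qquad E(\Lambda_xk-k_j)^{1/2}\lesssim2^{-j}R. \tag{6}$$

*Step 2: decomposing $x$.* Put $x_j=x\wedge2^{j+1}-x\wedge2^j$ and $c_j=\chi_j[x]$. Then $x=x\wedge1+\sum_{j\ge0}x_j$, and the sum is finite. Each $x_j$ lies in $S$. By Lemma 3(a),
$$E(x\wedge1)\lesssim W,\qquad E(x_j)\lesssim2^{2j(1-\alpha)}W,\qquad E(c_j)\lesssim2^{-2j\alpha}W. \tag{7}$$

Let $P$ and $P'$ be the spectral projections of $|x|$ and $|x^*|$ for $[0,2^{j-1}]$. Since $\sigma_j=1$ and $\beta_j=0$ on $[2^{j-1},\infty)$, we have $k_j=P'k_jP$. Also $\|k_j\|_\infty\le2$. On the other hand, $x_j$ and $c_j$ lie in $(1-P')\mathcal M(1-P)$. Hence, for every $|\xi|=1$,
$$\|c_j+\xi k_j/2\|_\infty\le1,\qquad\langle x_j,c_j+\xi k_j/2\rangle=\|x_j\|_1 .$$
Since $\|Tx_j\|_1\le\|x_j\|_1$, this gives $\operatorname{Re}a(x_j,c_j+\xi k_j/2)\ge0$. Choosing $\xi$ suitably, we obtain
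$$|a(x_j,k_j)|\le2\operatorname{Re}a(x_j,c_j).$$

*Step 3: summation.* By the last inequality and (5)–(7),
$$|a(x_j,\Lambda_xk)|\le2|a(x_j,c_j)|+|a(x_j,\Lambda_xk-k_j)|\lesssim2^{j(1-2\alpha)}W+2^{-j\alpha}W^{1/2}R .$$
Likewise $|a(x\wedge1,\Lambda_xk)|\lesssim W^{1/2}R$. Sum over $j$, using $2\alpha>1$, and let $R$ decrease to $(W+E(k))^{1/2}$. ∎

## 4. The two flows

Fix $0<\varepsilon\le\phi$ and $\gamma=e^{i\psi}$ with $|\psi|\le\phi-\varepsilon$. Put
$$r=\frac{p}{1-\varepsilon/(4\phi)},\qquad\text{so that}\qquad p<r\le\tfrac43p,\quad r-p\gtrsim\varepsilon .$$

Apply Stein interpolation to the family
$$\xi\mapsto\exp(-te^{\pm i\phi(1-\xi)}A),\qquad 0\le\operatorname{Re}\xi\le1.$$
These operators are contractions on $L^2$ throughout the strip, on $L^p$ on its left edge, and on $L^{2p}$ on its right edge. Taking $\xi=\varepsilon/(2\phi)$ shows that $e^{-zA}$ is contractive on $L^r$ for $\arg z=\pm(\phi-\varepsilon/2)$.

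Thus $a(x,x^{[r-1]})\in\overline\Sigma_{\pi/2-\phi+\varepsilon/2}$. Every $z$ in this sector satisfies $\operatorname{Re}(\gamma z)\ge\sin(\varepsilon/2)|z|$. Lemma 2(b) now yields
$$\operatorname{Re}\big(\gamma\,a(x,x^{[s-1]})\big)\gtrsim\varepsilon E(x^{[s/2]})\qquad(x\in L^s,\ s\in\{2,r\}). \tag{8}$$

For $x\in L^q$ and $y=x^{[q-1]}\in L^p$ we have $a^*(x,x^{[q-1]})=\overline{a(y,y^{[p-1]})}$. So (H) and Lemma 2(b), applied to $T^*$, give
$$\operatorname{Re}\big(\bar\gamma\,a^*(x,x^{[q-1]})\big)\gtrsim\varepsilon E(x^{[q/2]}). \tag{9}$$

We use the chain rule
$$\frac1s\frac d{dt}\|y\|_s^s=\operatorname{Re}\langle y',y^{[s-1]}\rangle\quad\text{a.e.}$$
in two situations: when $y$ is $C^1$ in $L^s$, and when $s\ge2$ and $y$ is locally Lipschitz in $L^2$ and bounded in $\mathcal M$. In both, the convexity inequality
$$\|z\|_s^s-\|y\|_s^s\ge s\operatorname{Re}\langle z-y,y^{[s-1]}\rangle$$
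shows that $\|y\|_s^s$ is locally Lipschitz. Comparing left and right difference quotients then gives the formula.

Fix $f,g\in S$ and set
$$u(t)=e^{-t\gamma A}f,\qquad v(t)=e^{-t\bar\gamma A^*}g .$$
Both are smooth curves in $S$, because $A$ and $A^*$ are bounded on $S$. The chain rule for $\|v\|_q^q$, inequality (9) and Lemma 3(b) give
$$\int_0^\infty\!\!\int_0^\infty W(v(t)/\rho)\,dt\,\rho^{q-1}d\rho\lesssim\varepsilon^{-1}\|g\|_q^q. \tag{10}$$

We truncate $u$ by constraining its evolution to a ball of $\mathcal M$. For $j\in\mathbb Z$ let
$$\lambda_j=2^j,\qquad K_j=\{x\in L^2:\|x\|_\infty\le\lambda_j\}.$$
The set $K_j$ is closed and convex in the real Hilbert space $(L^2,\operatorname{Re}\langle\cdot,\cdot\rangle)$. The operator $\gamma A$ is bounded and monotone, so its sum with the normal cone operator of $K_j$ is maximal monotone.

By the existence theorem for maximal monotone evolutions [Br, Lemme 2.4 and Théorème 3.1], there is an $L^2$-Lipschitz curve $w_j:[0,\infty)\to K_j$ with $w_j(0)=f\wedge\lambda_j$ such that, for a.e. $t$,
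$$w_j'+\gamma Aw_j=-\mu_j,\qquad\operatorname{Re}\langle\mu_j,x-w_j\rangle\le0\quad\text{for all }x\in K_j. \tag{11}$$
Here $\mu_j(t)\in L^2$. The solution is unique on every interval $[0,t_0]$.

Put
$$M_j=\|w_j(0)/\lambda_j\|_r^r=\tau\big(\min(|f|/\lambda_j,1)^r\big).$$
Summing two geometric series under the trace gives
$$\sum_j\lambda_j^pM_j\lesssim\varepsilon^{-1}\|f\|_p^p. \tag{12}$$

**Lemma 6.** *We have*
$$\int_0^\infty\|\mu_j\|_1\,dt\le\lambda_jM_j,\qquad \sum_j\lambda_j^{p-2}\int_0^\infty E(u-w_j)\,dt\lesssim\varepsilon^{-2}\|f\|_p^p .$$

*Proof.* Write $w=w_j/\lambda_j$ and $\mu=\mu_j/\lambda_j$. Taking the supremum over $x$ in (11) gives $\|\mu\|_1=\operatorname{Re}\langle\mu,w\rangle<\infty$.

The function $t+(t-t^{r-1})/r$ maps $[0,1]$ into itself. We may therefore test (11) with $x=\lambda_j\big(w+(w-w^{[r-1]})/r\big)$. This gives
$$\operatorname{Re}\langle\mu,w^{[r-1]}\rangle\ge\|\mu\|_1.$$
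By (8),
$$\frac1r\frac d{dt}\|w\|_r^r=-\operatorname{Re}\big(\gamma a(w,w^{[r-1]})\big)-\operatorname{Re}\langle\mu,w^{[r-1]}\rangle\le-\|\mu\|_1 .$$
Integration proves the first assertion.

Next let $d_j=w_{j+1}-w_j$. Then $\|d_j\|_\infty\le3\lambda_j$ and $\|d_j(0)\|_2^2\le\lambda_j^2M_j$. Since $w_j\in K_{j+1}$, (11) gives $\operatorname{Re}\langle\mu_{j+1},d_j\rangle\ge0$. Hence
$$\frac12\frac d{dt}\|d_j\|_2^2+\operatorname{Re}\big(\gamma a(d_j,d_j)\big)\le\operatorname{Re}\langle\mu_j,d_j\rangle\le3\lambda_j\|\mu_j\|_1 .$$
By (8) with $s=2$ and the first assertion,
$$\int_0^\infty E(d_j)\,dt\lesssim\varepsilon^{-1}\lambda_j^2M_j.$$

On any bounded time interval $u$ is bounded in $\mathcal M$. By uniqueness, $w_l=u$ on that interval for all large $l$. Thus $u-w_j=\sum_{l\ge j}d_l$, and Minkowski's inequality gives
$$\lambda_j^{p/2-1}\Big(\int_0^\infty E(u-w_j)\,dt\Big)^{1/2}\lesssim\varepsilon^{-1/2}\sum_{l\ge j}2^{-(l-j)(p/2-1)}(\lambda_l^pM_l)^{1/2}.$$
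Since $p>2$, Young's convolution inequality on $\ell^2(\mathbb Z)$ and (12) finish the proof. ∎

## 5. The bilinear estimate for $A=I-T$

Let $n$ be the least odd integer with $n\ge2p$. For $\rho>0$ put
$$z_\rho(t)=\beta[v(t)/\rho]^{[n]}.$$

**Lemma 7.** *For all $j\in\mathbb Z$ and $\rho>0$,*
$$\int_0^\infty|a(w_j/\lambda_j,z_\rho)|\,dt\lesssim\varepsilon^{-1}\big(M_j+\|\beta[g/\rho]\|_r^r\big)+\varepsilon^{-2}\int_0^\infty W(v/\rho)\,dt. \tag{13}$$

*Proof.* Write
$$w=w_j/\lambda_j,\qquad\mu=\mu_j/\lambda_j,\qquad x=v/\rho,\qquad b=\beta[x],\qquad W=W(x).$$
Lemma 3(a) gives $E(b)\lesssim W$. For a fixed $s\in(0,1/2]$ set
$$y=b+sw,\qquad k=y^{[r-1]},\qquad G_s=E(y^{[r/2]}).$$
Then $\|y\|_\infty\le1$. The exponents $r-1$, $n$ and $(n+1)/2$ are all at least $r/2$. Lemma 2(a), applied to $y^{[r/2]}$, therefore gives
$$E(k)+E(y^{[n]})+E(y^{[(n+1)/2]})\lesssim G_s. \tag{14}$$

*Step 1: bounding $\int G_s\,dt$.* We have
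$$b'=-\Lambda_x(\bar\gamma A^*x),\qquad sw'=-\gamma A(y-b)-s\mu.$$
By the chain rule and the symmetry of $\Lambda_x$,
$$\frac1r\frac d{dt}\|y\|_r^r=\operatorname{Re}\Big(-\gamma\,a(y,k)+\gamma\,a(b,k)-\bar\gamma\,a^*(x,\Lambda_xk)-s\langle\mu,k\rangle\Big).$$
Estimate the four terms by (8), (5), Lemma 5 and $\|k\|_\infty\le1$, respectively. Using (14), we obtain
$$\begin{aligned}\frac1r\frac d{dt}\|y\|_r^r&\le-c\,\varepsilon G_s+C\big(W+W^{1/2}G_s^{1/2}\big)+\|\mu\|_1\\&\le-\frac c2\,\varepsilon G_s+C'\varepsilon^{-1}W+\|\mu\|_1 .\end{aligned}$$
We have $\|y(0)\|_r^r\lesssim M_j+\|\beta[g/\rho]\|_r^r$. By Lemma 6, $\int_0^\infty\|\mu\|_1dt\le M_j$. Integrating in time shows that $\int_0^\infty G_s\,dt$ is at most a constant times the right side of (13).

*Step 2: passing to $s=0$.* Since $sw=y-b$,
$$s\,a(w,y^{[n]})=a(y,y^{[n]})-a(b,y^{[n]}).$$
By Lemma 2(c), (5) and (14),
$$s\,\big|a\big(w,(b+sw)^{[n]}\big)\big|\lesssim G_s+W .$$
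Because $n$ is odd, $s\mapsto a(w,(b+sw)^{[n]})$ is a polynomial of degree at most $n$ in the real variable $s$. Its value at $0$ is $a(w,z_\rho)$. Lagrange interpolation at the points $s_l=l/(2n+2)$, $1\le l\le n+1$, gives
$$|a(w,z_\rho)|\lesssim W+\sum_{l=1}^{n+1}G_{s_l}.$$
Integrate in time and apply Step 1. ∎

**Proposition 8.** *Under (H), for $f,g\in S$ and $|\psi|\le\phi-\varepsilon$,*
$$\int_0^\infty|\langle Ae^{-te^{i\psi}A}f,g\rangle|\,dt\lesssim\varepsilon^{-3}\|f\|_p\|g\|_q .$$

*Proof.* A change of variables gives $\int_0^\infty\beta(s/\rho)^nd\rho=c_ns$ for $s\ge0$, with $0<c_n<\infty$. Hence
$$c_nv=\int_0^\infty z_\rho\,d\rho.$$
This integral converges absolutely in $L^2$, since
$$\|z_\rho\|_2\le\min\big(\rho^{-1/2}\|v\|_1^{1/2},\ \rho^{-n}\|v\|_{2n}^n\big).$$

We now couple the two heights so that $\lambda_j^p\approx\rho^q$. Let $I_j=[\lambda_j^{p-1},\lambda_{j+1}^{p-1})$. These intervals partition $(0,\infty)$, and
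$$\lambda_j|I_j|\approx\lambda_j^p,\qquad\lambda_j\approx\rho^{q-1}\quad(\rho\in I_j).$$
For $\rho\in I_j$ split $u=w_j+(u-w_j)$. Since $E(z_\rho)\lesssim W(v/\rho)$, inequality (5) gives
$$|a(u,z_\rho)|\lesssim\lambda_j\Big(|a(w_j/\lambda_j,z_\rho)|+\lambda_j^{-2}E(u-w_j)+W(v/\rho)\Big).$$
Integrate over $t>0$ and $\rho\in I_j$, sum over $j$, and apply Lemma 7:
$$\begin{aligned}\int_0^\infty|a(u,v)|\,dt\lesssim{}&\varepsilon^{-1}\sum_j\lambda_j^pM_j+\sum_j\lambda_j^{p-2}\int_0^\infty E(u-w_j)\,dt\\&+\varepsilon^{-1}\int_0^\infty\|\beta[g/\rho]\|_r^r\,\rho^{q-1}d\rho+\varepsilon^{-2}\int_0^\infty\!\!\int_0^\infty W(v/\rho)\,dt\,\rho^{q-1}d\rho .\end{aligned}$$

The first two terms are $\lesssim\varepsilon^{-2}\|f\|_p^p$, by (12) and Lemma 6. The third is $\lesssim\varepsilon^{-1}\|g\|_q^q$, because $\beta^r\le\beta^2$ and
$$\int_0^\infty\beta(s/\rho)^2\rho^{q-1}d\rho=C_qs^q.$$
The fourth is $\lesssim\varepsilon^{-3}\|g\|_q^q$, by (10).

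Finally, $a(u(t),v(t))=\langle Ae^{-2t\gamma A}f,g\rangle$. Normalizing $\|f\|_p=\|g\|_q=1$ gives the result. ∎

## 6. Proofs of the theorems

### Proof of Theorem C

**The estimate (1).** Passing to the adjoint semigroup if necessary, we may assume $p>2$. For $h>0$, the resolvent
$$T=(I+hL)^{-1}=\int_0^\infty e^{-t}T_{ht}\,dt$$
is an absolute contraction. Let $A=I-T$. For $s\in\{2,p\}$, $x\in L^s$ and $y=Tx$, we have $x-y=hL_sy$. Therefore
$$\langle Ax,x^{[s-1]}\rangle=h\langle L_sy,y^{[s-1]}\rangle+\langle x-y,x^{[s-1]}-y^{[s-1]}\rangle .$$
The first term lies in $\overline\Sigma_{\pi/2-\phi}$ by the contractivity hypothesis. So does the second, by Lemma 2(e) and $\omega_s\le\pi/2-\phi$. Thus (H) holds.

By a change of the time variable, Proposition 8 holds for the Yosida approximation $A/h$, with a constant independent of $h$. As $h\to0$, we have $e^{-zA/h}f\to T_zf$ in $L^2$ for $z>0$. These functions of $z$ are uniformly bounded on $\Sigma_\phi$. By Vitali's theorem they converge throughout $\Sigma_\phi$, and so do their derivatives. Fatou's lemma gives (1) for $f,g\in S$. Density and a second use of Fatou's lemma give (1) for all $f\in L^p$ and $g\in L^q$.

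**The calculus.** The passage from (1) to the calculus is essentially [CDMY, Theorem 4.6]. We give a direct argument, which does not require injectivity. Write $L=L_p$, and choose $\nu$ and $\psi$ with
$$\pi/2-\phi<\nu<\min(\theta,\pi/2),\qquad\pi/2-\nu<\psi<\phi.$$

Let $m\in H_0^\infty(\Sigma_\theta)$. By Cauchy's theorem, the integrals of $m(\zeta)/\zeta$ and $m(\zeta)L(L+\zeta)^{-1}/\zeta$ over $\partial\Sigma_\nu$ vanish. The Cauchy formula for $m(L)$ can thus be written as
$$m(L)=-\frac1{2\pi i}\int_{\partial\Sigma_\nu}m(\zeta)Q(\zeta)\frac{d\zeta}\zeta,\qquad Q(\zeta)=L(L-\zeta)^{-1}-L(L+\zeta)^{-1}.$$

Let $f\in D(L)$ and $g\in L^q$. The function $F(z)=\langle LT_zf,g\rangle$ is bounded and holomorphic on $\Sigma_\phi$. For $\zeta=se^{\pm i\nu}$,
$$\langle Q(\zeta)f,g\rangle=\int_{e^{\pm i\psi}\mathbb R_+}e^{z\zeta}F(z)\,dz-\int_0^\infty e^{-t\zeta}F(t)\,dt .$$
In the first integral, replace the part $|z|\le1/s$ of the ray by the segment $[0,1/s]$ followed by a circular arc. On this segment, $|e^{t\zeta}-e^{-t\zeta}|\le Cst$. With $c=\min(\cos\nu,-\cos(\nu+\psi))>0$, we obtain
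$$|\langle Q(\zeta)f,g\rangle|\le C\int_0^\infty st\,e^{-cst}\big(|F(t)|+|F(te^{\pm i\psi})|\big)\,dt+\frac Cs\int_{-\psi}^{\psi}|F(e^{i\chi}/s)|\,d\chi .$$
Integrating against $ds/s$ gives
$$|\langle m(L)f,g\rangle|\le\frac Cc\,\sup_{\Sigma_\theta}|m|\;\sup_{|\chi|\le\psi}\int_0^\infty|F(te^{i\chi})|\,dt .$$
Now apply (1) and the density of $D(L)$. ∎

### Proof of Theorem A

The case $p=2$ is the spectral theorem. Let $p\ne2$ and $\phi=\pi/2-\omega_p$.

Apply Lemma 2(d) to $T_h$, divide by $h$ and let $h\to0$. This gives
$$\langle L_px,x^{[p-1]}\rangle\in\overline\Sigma_{\omega_p}\qquad(x\in D(L_p)).$$
By the Lumer–Phillips theorem, $(T_z)_{z\in\Sigma_\phi}$ is analytic and contractive on $L^p$. The same holds on $L^2$ by selfadjointness. Theorem C therefore gives the calculus for every $\theta>\omega_p$.

For general $m\in H^\infty(\Sigma_\theta)$ we may assume $\theta\le\pi/2$. The functions
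$$m_N(z)=m(z)\big(z/(1+z)^2\big)^{1/N}$$
lie in $H_0^\infty(\Sigma_\theta)$ and satisfy $|m_N|\le|m|$. Also $m_N(L)\to m(L)$ strongly on $L^2$. Testing against $f,g\in S$ gives the bound for $m(L)$.

For imaginary powers, the spectral theorem gives
$$\Gamma(1-is)\langle L^{is}f,g\rangle=\int_{e^{i\psi}\mathbb R_+}z^{-is}\langle LT_zf,g\rangle\,dz .$$
On this ray $|z^{-is}|=e^{s\psi}$. Take $\varepsilon=\phi/(1+|s|)$ and $\psi=-\operatorname{sgn}(s)(\phi-\varepsilon)$. The stated bound follows from (1) and Stirling's estimate
$$|\Gamma(1-is)|^{-1}\le C(1+|s|)^{-1/2}e^{\pi|s|/2}.\qquad∎$$

### Proof of Theorem B

**Part 1.** For $p=2$ this is von Neumann's inequality for the m-accretive operator $L$. Let $p\ne2$ and put $\vartheta=\pi/(2\theta)\in(0,1)$.

By Bochner subordination, $e^{-tL^\vartheta}$ is an average of the operators $T_s$ against a probability measure. It is therefore an absolute contraction. By von Neumann's inequality, $e^{-zL^\vartheta}$ is contractive on $L^2$ for $|\arg z|\le(1-\vartheta)\pi/2$.

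Choose $s\in(1,\infty)$ so that $p$ lies strictly between $2$ and $s$. Stein interpolation between $L^2$ and $L^s$ shows that this semigroup is analytic and contractive on $L^p$ in some sector $\Sigma_\phi$. Decreasing $\phi$ if necessary, we may apply Theorem C. It shows that $L_p^\vartheta$ has a bounded $H^\infty(\Sigma_{\pi/2})$ calculus.

If $m\in H_0^\infty(\Sigma_\theta)$, then $\tilde m(z)=m(z^{1/\vartheta})$ lies in $H_0^\infty(\Sigma_{\pi/2})$ and has the same supremum norm. The composition rule [Ha, Theorem 2.4.2] gives $m(L_p)=\tilde m(L_p^\vartheta)$. This proves part 1.

**Part 2.** This is the standard angle reduction, as in [JLX, Proposition 5.8]. For $1<s<\infty$ we have $L^s=\ker L_s\oplus\overline{\operatorname{ran}L_s}$, and these decompositions are consistent in $s$. Define imaginary powers to be zero on the kernel.

Part 1 gives $\|L_s^{it}\|\le Ce^{\theta|t|}$ for every $\theta>\pi/2$. On a Hilbert space, the angle of a bounded calculus equals the angle of sectoriality [Mc]. Hence $\|L_2^{it}\|\le Ce^{\theta_0|t|}$ for some $\theta_0<\pi/2$. Interpolating, with $\theta$ close enough to $\pi/2$, gives
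$$\|L_p^{it}\|\le Ce^{\theta_1|t|}\qquad\text{for some }\theta_1<\pi/2.$$

A bounded calculus of some angle, together with this growth bound, gives a bounded calculus of every angle greater than $\theta_1$ [CDMY, Theorem 5.4]. Finally, $L^p$ is a UMD space [PX]. On such a space, imaginary powers of exponential type less than $\pi/2$ imply maximal regularity [DV, PS]. ∎
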